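# Classicality for unitary groups of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a point of the big Hecke algebra of a definite unitary group is classical as soon as its Galois representation is strongly irreducible and de Rham with distinct Hodge–Tate weights. The rank and the prime $p$ are arbitrary, and nothing is assumed about the slope or the residual representation. The proof combines a connectedness theorem for semistable representations, an automorphy lifting theorem in which the residual image plays no role, and level raising at $p$.

**Contents**

1. Introduction
2. Families of local Galois representations
3. Automorphy lifting without residual hypotheses
4. The classicality theorem

## 1. Introduction

This paper starts from the question behind Jiang's study [J1] of locally analytic Shimura varieties. If a system of Hecke eigenvalues in completed cohomology has a de Rham Galois representation, is it classical?

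In regular weight this is known for modular curves (Pan [Pa2]), unitary Shimura curves (Qiu–Su [QS]) and Hilbert modular varieties (Jiang [J2], [J3]). In all these cases the Galois representation has dimension 2. In higher dimension the closest result is that of Breuil–Hellmann–Schraen [BHS], which treats generic crystalline points of finite slope under Taylor–Wiles hypotheses. We treat every dimension.

Fix a prime $p$ and an isomorphism $\mathbb C\cong\bar{\mathbb Q}_p$. Let $F$ be an imaginary CM field, $F^+$ its maximal totally real subfield, $c\in G_{F^+}$ a complex conjugation, and $\epsilon$ the cyclotomic character. We call a continuous representation $r:G_F\to GL_n(\bar{\mathbb Q}_p)$

- *regular* if it is unramified almost everywhere and de Rham above $p$, with $n$ distinct Hodge–Tate weights at each embedding;
- *polarized* if there is a perfect symmetric pairing with $\langle r(g)x,r(cgc)y\rangle=\epsilon^{1-n}(g)\langle x,y\rangle$;
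- *strongly irreducible* if it is irreducible on every open subgroup;
- *automorphic* if it is attached to a regular algebraic, conjugate self-dual, cuspidal representation of $GL_n(\mathbb A_F)$;
- *$p$-adically automorphic* if, for some finite set $S$, it lies in the Zariski closure of the automorphic points in the universal pseudodeformation space of $\bar r$ for the group $G_{F,S}$.

### 1.1. Classicality

**Theorem 1.1.1** (Theorem 4.3.1). *A regular, strongly irreducible, $p$-adically automorphic representation of $G_F$ is automorphic.*

To state this in terms of completed cohomology, suppose that $F/F^+$ is unramified at all finite places and split above $p$. Let $\mathbf G/F^+$ be a unitary group in $n$ variables, compact at infinity and quasi-split at all finite places. Let $U^p=\prod U_v$ be a tame level, hyperspecial at the inert places. Write $\tilde H^0(U^p)$ for the space of continuous $p$-adic functions on $\mathbf G(F^+)\backslash\mathbf G(\mathbb A^\infty_{F^+})/U^p$, and $\mathbb T(U^p)$ for its Hecke algebra. Each continuous homomorphism $x:\mathbb T(U^p)\to\bar{\mathbb Q}_p$ has a Galois representation $\rho_x$.

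**Theorem 1.1.2** (Corollary 4.3.2). *If $\rho_x$ is regular and strongly irreducible, then $\tilde H^0(U^p)[x]$ contains a nonzero locally algebraic vector.*

**Remark 1.1.3.** The prime $p$ may be $2$ and may ramify in $F^+$. The residual representation may be trivial, and $\rho_x$ need not be trianguline or potentially crystalline. We do not even assume that $\tilde H^0(U^p)[x]\ne0$.

Strong irreducibility is more than the absolute irreducibility assumed in [J3]. For a regular representation it excludes in addition the induced ones, which we do not treat. We do not use the Fontaine operator, and we obtain no description of the locally analytic vectors.

### 1.2. Linking local representations

We say that two local Galois representations are *linked*, written $r\sim r'$, if after a finite extension of the local field they lie in one irreducible family. At $p$ the family must be semistable (Definition 2.1.1).

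**Theorem 1.2.1** (Theorem 2.4.1). *Let $r,r'$ be de Rham representations with the same labelled Hodge–Tate weights, whose monodromy operators have the same Jordan type. Then, over a finite extension, $r\otimes\xi\sim r'\otimes\xi$ for an explicit sum of characters $\xi$.*

As in Kisin's work [Ki3], we connect Breuil–Kisin modules by moving lattices modulo $p$. In higher weight the resulting families are not semistable: they carry Hodge–Pink lattices [GL] rather than filtrations. We make them semistable over a larger field by using Colmez's theorem that $\bar{\mathbb Q}_p$ is dense in $B_{dR}^+$. The harmlessness of the factor $\xi$ for automorphy is Harris's tensor product trick, in the form used in [BLGGT].

### 1.3. Automorphy lifting

**Theorem 1.3.1** (Theorem 3.1.1). *Let $r_0,r_1$ be regular and polarized, congruent modulo $p$, and linked at every finite place. Suppose that their images in characteristic zero are large in the sense of Theorem 3.1.1 (3). If $r_1$ is automorphic, so is $r_0$.*

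Patching near one characteristic zero point, with no residual hypothesis, is due to Pan [Pa1] and Newton–Thorne [NT]. We use the main theorem of [NT]. For $GL_2$, Thorne [Th] has introduced an approach to modularity that allows a small residual image; see also [DT].

Two further ideas let us pass between distant points. First, over a soluble extension we join $r_0$ to $r_1$ by an approximate family. It is as accurate as we like, while its obstructions are killed by a fixed power of $p$. Second, we take coinvariants for the Weyl group at the Taylor–Wiles places. The denominators caused by a small residual image are then bounded independently of the number of such places.

To deduce Theorem 1.1.1 for a representation $\rho$, we need an automorphic representation with the weights and monodromy of $\rho$. We find one by counting, after tensoring $\rho$ with an induced representation.

### 1.4. Organization of the paper

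Section 2 is local and proves Theorem 1.2.1. Section 3 proves Theorem 1.3.1 and needs only §2.1 from Section 2. Section 4 combines the two.

### 1.5. Notation

The coefficient field $E/\mathbb Q_p$ is finite and is enlarged when necessary. It has integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. The character $\epsilon$ has weight $-1$.

A polarized representation extends to a homomorphism $G_{F^+}\to\mathcal G_n$ with multiplier $\epsilon^{1-n}\delta_{F/F^+}^n$, where $\mathcal G_n$ is the group of [CHT, §2.1]. All lifts are taken with this multiplier. The image of a complex conjugation is given by an invertible symmetric matrix, so it always lifts to an involution.

We use the following known facts.

**(S1)** A *soluble extension* of $F$ means $F'^+F$, where $F'^+/F^+$ is a totally real tower of cyclic extensions. There are soluble extensions whose completions at finitely many places contain given fields, and which are linearly disjoint from a given number field [CHT, Lemma 4.1.2]. Compact $p$-adic Lie groups have open Frattini subgroups. So we can, and always do, choose these extensions to preserve the joint image of the representations in play, including $\epsilon$. A polarized representation that is irreducible over such an extension is automorphic if and only if its restriction is [BLGGT, Lemma 2.2.2].

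**(S2)** Let $M=M^+F$, with $M^+/F^+$ totally real and cyclic of degree $d$. There are algebraic characters $\theta$ of $G_M$ with $\theta\theta^c=\epsilon^{-w}$ and any weights $a_\tau$ satisfying $a_\tau+a_{\tau c}=w$ [BLGGT, §A.2]. If $r$ is polarized and $\theta\theta^c=\epsilon^{n-nd}$, then $r\otimes\operatorname{Ind}\theta$ is polarized. If it is also regular and irreducible, it is automorphic if and only if $r$ is ([AC], [BLGGT, Lemmas 2.2.2, 2.2.4]).

**(S3)** If $F/F^+$ is unramified at all finite places and $4\mid[F^+:\mathbb Q]$, a group $\mathbf G$ as in §1.1 exists in each rank. We have the following by [La], [Ca].

- Each automorphic representation $\pi$ of $\mathbf G$ has a regular Galois representation $r(\pi)$, compatible with local Langlands at split places up to semisimplification. It is semistable where $\pi$ has Iwahori-fixed vectors.
- If $r(\pi)$ is irreducible, it is automorphic.
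- If $r(\pi)$ is irreducible, or if the weight is strictly dominant, then $\pi$ is generic at split places and the compatibility includes monodromy.
- Automorphic Galois representations are pure at all places. Those unramified at the inert places are of the form $r(\pi)$, with $\pi$ unramified there.

**(S4)** Let $Z$ be a connected normal rigid space, Zariski open in a quasi-Stein space. Then any two classical points lie in a connected affinoid open subset: remove a hypersurface and exhaust by affinoids. The generic fibre of a normal, complete, local Noetherian, $\mathcal O$-flat domain is connected, as are its nonempty Zariski open subsets [Con].

## 2. Families of local Galois representations

In §2.1 we define linking. In §2.2 we turn families of Breuil–Kisin modules into semistable families. In §2.3 we construct such families without regard to monodromy, and in §2.4 we add the monodromy operator.

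### 2.1. Linked representations

Let $K/\mathbb Q_\ell$ be finite. If $\ell=p$, all representations are assumed de Rham. The *monodromy type* of a representation is the Jordan type of its monodromy operator.

**Definition 2.1.1.** A *family* is a continuous homomorphism $G_K\to GL_n(\mathcal O(Y))$, where $Y$ is a connected normal affinoid over $E$. If $\ell=p$, we require all classical specializations to be semistable with the same labelled weights. We write $r\sim r'$ if, after enlarging $K$ and $E$, both are isomorphic to specializations of one family at $E$-points.

This relation is preserved by restriction, by duality, and by tensoring with a fixed representation.

**Lemma 2.1.2.**

1. *If $r\sim r'$, the family can be chosen to specialize to $r$ and $r'$ in any given bases.*
2. *A chain $r_0\sim r_1\sim\dots\sim r_s$ gives $r_0\sim r_s$ in each of two cases: (a) $\ell\ne p$ and $r_1,\dots,r_{s-1}$ are pure; (b) $\ell=p$ and all members of all the families have the same monodromy type.*
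3. *If $\ell\neq p$ and $r,r'$ have the same monodromy type, then $r\sim r'$.*

*Proof.* (1) Elementary matrices generate $SL_n(E)$. So each element is $g(1)$ for some $g\in SL_n(E[x])$ with $g(0)=1$. Conjugate by $g$ over the product of $Y$ with a disc.

(2) By (1), the families match as matrices. After enlarging $K$ they are trivial modulo $\varpi$, by continuity. They therefore map to $\operatorname{Spec}R[1/p]$, where $R$ is the lifting ring of the trivial representation, or its semistable quotient of the given weights if $\ell=p$. Each family has irreducible image.

In case (a), pure points lie on only one component [BLGGT, Lemma 1.3.2]. In case (b), $\operatorname{Spec}R[1/p]$ is formally smooth over the moduli of $(\varphi,N)$-modules [Ki2, §§3.2–3.3]. The locus in that moduli where $N$ has given type is smooth, since for fixed $N$ the possible Frobenius maps form a torsor under its centralizer. Hence the corresponding locally closed subscheme of $\operatorname{Spec}R[1/p]$ is regular.

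In both cases $r_0$ and $r_s$ lie on one irreducible closed subset. Normalize it and apply (S4).

(3) After enlarging $K$ and conjugating, inertia acts in both representations through $\exp(t_pN)$ with the same $N$, where $t_p$ is the tame character. A Frobenius lift acts by $\exp X$ and $\exp X'$, where $X,X'$ are small and $X-X'$ commutes with $N$. Use $\exp(X+x(X'-X))$ over the unit disc. ∎

### 2.2. From Breuil–Kisin modules to semistable families

**Notation 2.2.1.** From now on $\ell=p$. Let $k$ be the residue field, $q=p^f$ its order, $K_0=W(k)[1/p]$ and $e=[K:K_0]$. Fix a uniformizer $\pi$ with Eisenstein polynomial $\mathsf E(u)$. Put $\mathfrak S_R=(W(k)\otimes R)[[u]]$, with the $R$-linear Frobenius $\varphi(u)=u^p$. We map $u$ to $[\pi^\flat]\in A_{\inf}$.

Fix a Hodge type $\mu=(\mu_\tau)_{\tau:K\to E}$ with entries in $[0,h]$.

**Definition 2.2.2.** Let $R$ be $\mathcal O$-flat and topologically of finite type. A *Frobenius matrix* over $R$ is a matrix $\Phi\in M_n(\mathfrak S_R)$ such that $\mathsf E^h\Phi^{-1}\in M_n(\mathfrak S_R)$ and
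$$\Phi\equiv\bar Z^{-1}\varphi(\bar Z)\pmod\varpi\quad\text{for some }\bar Z\in GL_n((\mathfrak S_R/\varpi)[1/u]).$$
It has *type* $\mu$ at a point of $\operatorname{Sp}R[1/p]$ if its elementary divisors at each $u=\tau(\pi)$ are $\mu_\tau$. Put $b=\Phi(0)$.

A *Kisin family* consists of the following data:

- a Frobenius matrix $\Phi$ over some $R$;
- a connected normal affinoid $Y\to\operatorname{Sp}R[1/p]$ on which $\Phi$ has type $\mu$;
- a matrix $N\in M_n(K_0\otimes\mathcal O(Y))$ of constant Jordan type with $Nb=pb\varphi(N)$.

Its specializations $(\Phi,N)$ at $E$-points are *Kisin pairs*. Let $\approx$ be the equivalence relation generated by isomorphism and by membership in a common Kisin family.

By [Ki1], a semistable representation $r$ of type $\mu$ with trivial reduction has a Kisin pair, and $(b\varphi,N)$ is the $(\varphi,N)$-module $D_{st}(r)$. The construction respects sums and tensor products.

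**Proposition 2.2.3.** *If the Kisin pairs of two such representations are equivalent, then the representations are joined by a chain as in Lemma 2.1.2 (2b).*

We first construct a period matrix. Put $B^+=B^+_{\max}$ and $\mathcal A=\mathcal O(Y)$. A subscript $\mathcal A$ denotes the completed tensor product with $\mathcal A$ over $\mathbb Q_p$.

**Lemma 2.2.4.** *A Kisin family has a matrix $U(u)$, convergent on the open unit disc, with $U(0)=1$ and $\Phi\varphi(U)=Ub$. There is also a matrix $X\in GL_n(B^+_{dR,\mathcal A})\cdot U$ such that*
$$X,\ t^hX^{-1}\in M_n(B^+_{\mathcal A}),\qquad\varphi(X)=Xb.$$

*Proof.* Put $U_0=1$ and $U_{i+1}=\Phi\varphi(U_i)b^{-1}$. Then $U_{i+1}-U_i\in u^{p^i}p^{-h(i+1)}M_n(\mathfrak S_R)$. So $U=\lim U_i$ converges on the open disc and in $B^+_{\mathcal A}$. The same estimate shows that $\lambda^hU^{-1}$ converges, where $\lambda=\prod_{i\ge0}\varphi^i(\mathsf E/\mathsf E(0))$.

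Let $\mathbf A$ be the $(p,u)$-adic completion of $A_{\inf}\otimes R$, and $\mathbf A'$ the $p$-adic completion of $\mathbf A[1/u]$. The module $\mathbf A'/\varpi$ is a completed direct sum of copies of $\mathbb C_p^\flat$, so $\varphi-1$ is surjective on it. Hence $\bar Z$ lifts to $Z\in GL_n(\mathbf A')$ with $\varphi(Z)=Z\Phi$.

Modulo any power of $p$, if $Z$ has entries in $u^{-a}\mathbf A$, then $Z=\varphi^{-1}(Z\Phi)$ has entries in $u^{-a/p}\mathbf A$. Iterating gives $Z\in M_n(\mathbf A)$.

Choose $\mathfrak t\in A_{\inf}$, nonzero modulo $p$, with $\varphi(\mathfrak t)=(p\mathsf E/\mathsf E(0))\mathfrak t$. The same argument gives $\mathfrak t^hZ^{-1}\in M_n(\mathbf A)$. The element $\mathfrak t\lambda$ lies in $\operatorname{Fil}^1(B^+)^{\varphi=p}=\mathbb Q_pt$. In particular $\mathfrak t$ is a unit of $B_{dR}^+$. Take $X=ZU$. ∎

*Proof of Proposition 2.2.3.*

*Step 1: frames.* Let $L=\pm\log(u/\pi)\in K[[u-\pi]]$. We choose the sign so that, for a filtered $(\varphi,N)$-module $D$ over any finite extension of $K$, setting $\log[\pi^\flat]=0$ identifies $V_{st}(D)$ with
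$$\{v\in(D\otimes B^+[1/t])^{\varphi=1}:\ e^{LN}v\in\operatorname{Fil}^0(D\otimes B_{dR})\}.$$

For a Kisin family put $\Xi=X^{-1}(B^+_{dR,\mathcal A})^n$. It is spanned by the columns of $U^{-1}=b\varphi(U)^{-1}\Phi^{-1}$, and $\varphi(U)$ is invertible at $u=\pi$. So $\Xi$ has relative position $-\mu$ at each point. A *frame* is a matrix $\gamma\in GL_n(B^+_{dR,\mathcal A}/t^h)$ with
$$e^{LN}\Xi=\gamma\,t^{-\mu}(B^+_{dR,\mathcal A})^n.$$
For the pair of a semistable representation, the construction of [Ki1, §1.2] says that $e^{LN}\Xi=\operatorname{Fil}^0(D\otimes B_{dR})$. In that case a basis adapted to the Hodge filtration is a frame in $GL_n(K\otimes E)$.

Consider the matrices $\gamma$ over $(K\otimes\mathcal A)[u]/(u-\pi)^h$ for which $Ue^{-LN}\gamma(u-\pi)^{-\mu}$ has no pole. They form the kernel of a map of constant rank on the reduced space $Y$, hence a vector bundle. Its invertible sections are frames. So frames of this form at two given points extend to a Zariski open neighbourhood of both. By (S4) we may shrink $Y$ into that neighbourhood.

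*Step 2: a split surjection.* Define Banach $\mathcal A$-modules
$$\mathsf V=\{v\in t^{-h}(B^+_{\mathcal A})^n:b\varphi(v)=v\},\qquad\mathsf Q=t^{-h}(B^+_{dR,\mathcal A})^n/t^{-\mu}(B^+_{dR,\mathcal A})^n.$$
For invertible $\gamma$, let $\alpha_\gamma:\mathsf V\to\mathsf Q$ be $v\mapsto\gamma^{-1}e^{LN}v$. We claim that, if $\gamma$ is a frame, then $\alpha_\gamma$ has a continuous $\mathcal A$-linear section and has kernel $X^{-1}\mathcal A^n$.

We use the split exact sequence of Banach spaces
$$0\to\mathbb Q_p\to(t^{-h}B^+)^{\varphi=1}\to t^{-h}B_{dR}^+/B_{dR}^+\to0.$$
For $v\in\mathsf V$ the vector $Xv$ is fixed by $\varphi$. We have $\alpha_\gamma(v)=0$ exactly when $Xv$ has no pole, which gives the kernel.

Given $z\in\mathsf Q$, lift $Xe^{-LN}\gamma z$ by the splitting to a $\varphi$-fixed vector $w$, and put $v=X^{-1}w\in t^{-2h}(B^+_{\mathcal A})^n$. Then $\varphi(v)=b^{-1}v$, so every $\varphi^i(v)$ has a pole of order at most $h$ in $B_{dR}$. Now
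$$tB^+=\{x\in B^+:\varphi^i(x)\in\operatorname{Fil}^1\text{ for all }i\ge0\}$$
by [Co1, §III.3]. This is a closed ideal, so division by $t$ is continuous and the description extends to $B^+_{\mathcal A}$. Thus $v\in\mathsf V$, and $z\mapsto v$ is the required section.

*Step 3: perturbation.* If $\gamma'$ is close to a frame $\gamma$, then $\alpha_{\gamma'}$ composed with this section is invertible. So $\alpha_{\gamma'}$ is again split surjective, and its kernel is free of rank $n$. These constructions commute with specialization.

Since $\bar K$ is dense in $B_{dR}^+/t^h$ [Co2], we can take $\gamma'\in GL_n(K'\otimes\mathcal A)$ with $K'/K$ finite. Then $\gamma'$ defines a filtration of type $\mu$, hence a family $D$ of filtered $(\varphi,N)$-modules over $K'$. The kernel of $\alpha_{\gamma'}$ is stable under the continuous action of $G_{K'}$ transported from $(D\otimes B_{st})^{N=0}$.

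Its fibre at a point $y$ is $V_{st}(D_y)$, by the description of $tB^+$ above. This space has the same finite dimension as $D_y$, so $D_y$ is admissible [CF, §4]. We have obtained a family in the sense of Definition 2.1.1, with constant monodromy type.

*Step 4: gluing.* Take a chain of Kisin families between the two given pairs. At each junction choose a frame over $(K\otimes E)[u]/(u-\pi)^h$. At the two ends choose the frames given by the Hodge filtrations. Extend these frames over each family by Step 1.

Approximate the frames at the junctions by algebraic matrices, leaving the two ends unchanged. On each family we can choose $\gamma'$ with exactly these values, by correcting an approximation with functions that separate the two marked points. Step 3 now gives the chain. ∎

### 2.3. Connecting Frobenius matrices

Write $\mathfrak S_{\mathcal O}=\prod_j\mathcal O[[u]]$, where $j$ runs over the embeddings $K_0\to E$. Let $\phi$ be the linear operator $(b\varphi)^f$ on one fixed factor of $(K_0\otimes E)^n$. It determines the $\varphi$-module. Monodromy operators correspond to endomorphisms $N$ of that factor with $N\phi=q\phi N$. Call $\Phi$ *good* if it has type $\mu$ and $\phi$ has distinct eigenvalues.

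Let $\Lambda(\tau,i)$ be the diagonal matrix whose first $i$ entries are $u-\tau(\pi)$ in the factor $\tau|_{K_0}$, all other entries being $1$. Let $\Lambda_1,\dots,\Lambda_s$ be the list of such matrices whose product has type $\mu$, with $i$ non-increasing for each $\tau$. For $g\in GL_n(\mathfrak S_R)^{s+1}$ put
$$\Phi(g)=g_0\Lambda_1g_1\cdots\Lambda_sg_s.$$
Then $\mathsf E^h\Phi(g)^{-1}$ is integral, and the type is everywhere at most $\mu$. So being good is a Zariski open condition.

**Lemma 2.3.1.** *Every Frobenius matrix of type $\mu$ over $\mathcal O$ is of the form $\Phi(g)$. Every $\bar g$ over $\mathbb F$ has a lift $g$ with $\Phi(g)$ good.*

*Proof.* If $\Lambda_1=\Lambda(\tau,i)$, the value of $\Phi$ at $u=\tau(\pi)$ has rank $n-i$. Saturating its image gives $\Phi=g_0\Lambda_1\Phi'$, where the positive entries of $\mu_\tau$ have dropped by one. Continue by induction.

Being good is a nonempty Zariski open condition on $g$ modulo $u\mathsf E^{h+1}$. The lifts of $\bar g$ are Zariski dense in that finite-dimensional space. ∎

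**Proposition 2.3.2.** *Let $H\ge2pw$, and suppose that $a=eH/(2p-2)$ is an integer. Suppose that each $\mu_\tau$ has half of its entries in $[0,w]$ and half in $[H,H+w]$. Let $L_{\rm st}=(\mathfrak S_{\mathcal O}/\varpi)^n$. Consider the good Frobenius matrices for which the columns of some $\bar Z$ span a lattice $L$ with*
$$u^{a+ew}L_{\rm st}\subset L\subset u^aL_{\rm st}.\tag{2.1}$$
*Any two are joined by a chain of Kisin families, with $N=0$, all of whose members are good.*

*Proof.* Put $\mu_j=\sum_{\tau|j}\mu_\tau$. Let $\mathcal S$ be the variety of lattices satisfying (2.1) for which $\varphi^*L$ has index $|\mu_j|$ relative to $L$ in each factor $j$. This condition determines the index of each factor of $L$ in $L_{\rm st}$. So $\mathcal S$ is a product of Schubert varieties, and is connected.

For $L\in\mathcal S$, the elementary divisors of $\varphi^*L$ relative to $L$ lie in
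$$[eH/2-ew,\ eH/2+pew]\subset[ew,eH].$$
Half of the entries of $\mu_j$ are at least $eH$, and half are at most $ew$. Comparing partial sums shows that the relative position is at most $\mu_j$.

Let $\mathcal K$ be the projective variety of chains $L=L_0\supset\dots\supset L_s=\varphi^*L$, where $L\in\mathcal S$ and the $i$-th step has the type of $\Lambda_i\bmod\varpi$. The fibres of $\mathcal K\to\mathcal S$ are fibres of convolution morphisms. These are proper and birational onto Schubert varieties, which are normal [Fa]. So the fibres are nonempty and connected, and $\mathcal K$ is connected.

At a point of $\mathcal K$, choose a basis $\bar Z$ of $L$ and a basis of each $L_{i-1}$ adapted to $L_i$. These give $\bar g$ with $\varphi(\bar Z)=\bar Z\Phi(\bar g)$. By Lemma 2.3.1, our two matrices lift data of this kind.

Join the two points of $\mathcal K$ by a chain of smooth connected affine curves $C\to\mathcal K$. At each junction choose bases and a good lift. After shrinking $C$, the bases at its two marked points extend over $C$. This gives $\bar g$ over $\mathcal O(C)$.

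Lift $C$ to a smooth formal curve $\operatorname{Spf}R_0$, lift the marked points to $z,z'$, and lift $\bar g$ to $\tilde g$. If $g,g'$ are the chosen good lifts at the marked points, use
$$\tilde g+x(g-\tilde g(z))+x'(g'-\tilde g(z'))\qquad\text{over }R_0\langle x,x'\rangle.$$
Its good locus is Zariski open and contains $(z,1,0)$ and $(z',0,1)$. Apply (S4). ∎

### 2.4. Moving the monodromy operator

**Theorem 2.4.1.** *Let $r,r'$ be de Rham representations of $G_K$ with the same labelled weights, all in an interval of length $w$. Suppose that they have the same monodromy type, whose parts all divide $m$. Let $H\ge2pw$ be a positive even integer.*

*Let $s_1,s_2:\operatorname{Hom}(K,E)\to\{\pm1\}$ be such that $s_1$ has mean $0$ above each embedding of $K_0$, and $s_2$ has mean $1/(2H)$. Let $\xi=\bigoplus\chi_{ij}$, where $i=\pm\frac12$, $j=-\frac{m-1}2,\dots,\frac{m-1}2$, and $\chi_{ij}$ is a de Rham character of $\tau$-weight*
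$$H\,(s_1(\tau)\,i+2s_2(\tau)\,j).$$
*Then $r\otimes\xi\sim r'\otimes\xi$.*

*Proof.* The hypotheses persist when $K$ is enlarged. Two de Rham characters with equal weights then differ by an unramified character close to $1$, which can be moved to $1$ along a disc. This does not change monodromy types. So by Lemma 2.1.2 (2b) and Proposition 2.2.3, we may choose the $\chi_{ij}$ conveniently, and it suffices to compare Kisin pairs.

After Tate twists, we assume that $r,r'$ have weights in $[0,w]$ and that $\xi=\xi_1\otimes\xi_2$, with the following properties.

- $\xi_1$ is a sum of two crystalline characters, with weights $\{0,H\}$ at each $\tau$ and with equal eigenvalues of $\phi$.
- $\xi_2$ is a sum of $m$ crystalline characters with nonnegative weights, on which $\phi$ has eigenvalues $\beta,q\beta,\dots,q^{m-1}\beta$.

This is possible because the valuation of $\phi$ on a character is $f$ times its mean weight.

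Over an extension of degree $\dim r$, distribute the weights of $r$ cyclically among the extensions of each $\tau$. This gives a sum of crystalline characters $r_*$ with the weights of $r$ and with scalar $\phi$. Enlarge $K$ so that all these representations are semistable with trivial reduction.

The lattice $L$ of $r$ satisfies $u^{ew}L\subset\varphi^*L\subset L$. Since $\varphi^*$ multiplies elementary divisors relative to $L_{\rm st}$ by $p$, we get $u^{ew}L_{\rm st}\subset L\subset L_{\rm st}$. By the condition on $s_1$, both characters of $\xi_1$ have lattice generated by $u^a$, with $(p-1)a=eH/2$. Thus $r\otimes\xi_1$ satisfies (2.1), and so does $r_*\otimes\xi_1$.

Let $(\Phi,N)$ be the pair of $r\otimes\xi_1$. Let $\Phi_*$ and $\Psi$ be diagonal Frobenius matrices of $r_*\otimes\xi_1$ and $\xi_2$. For $d\mid m$, let $N_d$ be the monodromy operator on $\Psi$ that joins consecutive eigenlines into $m/d$ strings of length $d$. Let $(d_i)$ be a list containing $d$ copies of $d$ for each Jordan block of $N$ of size $d$. Write $e_i$ for the coordinate projectors. We claim that
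$$(\Phi\otimes\Psi,\ N\otimes1)\ \approx\ \Big(\Phi_*\otimes\Psi,\ \sum_ie_i\otimes N_{d_i}\Big).\tag{2.2}$$
The right side is the same for $r'$, so the claim proves the theorem.

The automorphism group of a $\varphi$-module is Zariski open in a vector space. Hence conjugating the monodromy operator by such an automorphism does not change the class of a pair. In particular, the order of the $d_i$ does not matter.

First move $\Phi$ along a line to $(1+\varpi C)\Phi$, where $C$ is a constant integral matrix commuting with $N$. The solutions $\phi$ of $N\phi=q\phi N$ form a coset of the centralizer of $N$, and some of them have distinct eigenvalues. So we may assume that $\Phi$ is good. Its eigenlines then form strings under $N$.

The $\varphi$-module of $\Psi$ is a sum of $m/d$ strings of length $d$. On the tensor product of two strings of length $d$, exchanging the factors is an automorphism of the $\varphi$-module. So we may replace $N\otimes1$ by $\sum_\alpha e_\alpha\otimes N_{d(\alpha)}$. Here $e_\alpha$ projects onto an eigenline of $\phi$, and $d(\alpha)$ is the length of its string.

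This operator depends only on a labelling of the eigenvalues by the integers $d(\alpha)$. Choose a constant diagonal $g\equiv1\pmod\varpi$ with $g\Phi_*$ good, and join $\Phi$ to $g\Phi_*$ by Proposition 2.3.2. Over each family in the chain, the labelling extends to a connected finite étale cover. So the operator travels along the chain with constant Jordan type. Finally move $g$ to $1$ through diagonal matrices, keeping the projectors fixed. This proves (2.2). ∎

## 3. Automorphy lifting without residual hypotheses

In §3.1 we state the lifting theorem and construct an approximate family joining the two representations. In §3.2 we make the family arbitrarily accurate by allowing ramification at Taylor–Wiles places. In §3.3 we patch along it.

### 3.1. An approximate family

**Theorem 3.1.1.** *Let $r_0,r_1:G_F\to GL_n(\bar{\mathbb Q}_p)$ be regular and polarized. Assume the following.*

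1. *$\bar r_0^{\,ss}\cong\bar r_1^{\,ss}$.*
2. *$r_0|_{G_{F_v}}\sim r_1|_{G_{F_v}}$ for all finite $v$.*
3. *There is $z\in G_F$ with $r_0(z),r_1(z)$ scalar and $\epsilon(z)\ne1$. There are $g_1,\dots,g_s\in G_{F(\zeta_{p^\infty})}$ whose images under each of $r_0,r_1$ have distinct eigenvalues and span $M_n(\bar{\mathbb Q}_p)$.*
4. *$r_1$ is automorphic.*

*Then $r_0$ is automorphic.*

The proof occupies this section. By (S1) we may assume that (S3) applies. We may also assume that $r_0,r_1$ are unramified outside a finite set $S$ of split places of $F^+$, containing the places above $p$ and at least one other. Above each split place we fix a place of $F$.

**Lemma 3.1.2.** *After conjugation, $r_0,r_1:G_{F^+}\to\mathcal G_n(\mathcal O)$ are congruent modulo $\varpi^2$.*

*Proof.* Each has a self-dual lattice $\Lambda$ [CHT, Lemma 2.1.5]. Suppose that $\bar\Lambda$ has an isotropic irreducible submodule $W$. Let $\Lambda_W\subset\Lambda_{W^\perp}$ be the preimages of $W\subset W^\perp$. Adjoin $\varpi'=\varpi^{1/3}$. Then
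$$\varpi'^{-1}\Lambda_W+\Lambda_{W^\perp}+\varpi'\Lambda$$
is a stable self-dual lattice. Its reduction is the orthogonal sum of $W^\perp/W$ and the hyperbolic space on $W$.

Repeating this gives a sum of hyperbolic spaces on irreducible modules and a module with no nonzero isotropic submodule over $\bar{\mathbb F}$. The latter is an orthogonal sum of pairwise non-isomorphic irreducibles. So the resulting module with pairing is determined by $\bar r_i^{\,ss}$. This gives a congruence modulo $\varpi$, and one more ramified extension of $E$ finishes the proof. ∎

**Construction 3.1.3.** Put $B=\mathcal O[[u]]$ and $J=(u(u-\varpi^2))$. Evaluation at $u=0$ and $u=\varpi^2$ identifies $B/J$ with the ring of pairs congruent modulo $\varpi^2$.

Let $\Gamma_0\subset\mathcal G_n(B/J)\times\mathbb Z_p^\times$ be the image of $(r_0,r_1,\epsilon)$. Let $\Gamma$ be the group of all lifts of its elements to $\mathcal G_n(B)\times\mathbb Z_p^\times$ with constant multiplier. Let $\Gamma_m$ be its image modulo $\mathfrak m_B^mJ$.

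Lift $z$ to a scalar in $\Gamma$, and lift the $g_i$ arbitrarily. By (3) there is $\delta\in B$, nonzero at both points, which is divisible by every $\operatorname{disc}(g_i)$ and satisfies $\delta M_n(B)\subset\sum Bg_i$. Let $Y_0$ be a connected affinoid in $\{|u|\le|\varpi^2|,\ \delta\ne0\}$ containing both points.

For $v\in S$, choose a family $\mathcal R_v:G_{K_v}\to GL_n(\mathcal O(Y_v))$ that specializes to the matrices $r_0,r_1$, where $K_v/F_v$ is finite. Take $K_v$ so large that $\mathcal R_v\equiv1\pmod{\varpi^2}$. Put $Y=Y_0\times\prod_{v\in S}Y_v$, and choose $e_0$ with $\varpi^{e_0}/\delta$ topologically nilpotent on $Y$.

Let $A\subset\mathcal O(Y)$ be the closed $\mathcal O$-algebra generated by $u/\varpi$, $\varpi^{e_0}/\delta$ and the entries of $(\mathcal R_v(g)-1)/\varpi$, where $g$ runs through finitely many topological generators of each $G_{K_v}$. Then $A$ is a complete Noetherian local domain.

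The two marked points of $Y$ give primes $\mathfrak p_0,\mathfrak p_1\subset A$ with quotient $\mathcal O$. Put $I=\mathfrak p_0\cap\mathfrak p_1$. We have $I\cap\varpi^mA=\varpi^mI$, and $\mathfrak m_B^mJ\subset\varpi^mI$. Finally set
$$e=2e_0+v_\varpi(2(\epsilon(z)-1)),\qquad m_0=2e+v_\varpi(n!)+1.$$

The ring $A$ and these integers stay fixed while we enlarge $F$.

**Lemma 3.1.4.** *For every $m$, over some soluble extension, $(r_0,r_1,\epsilon)$ lifts to a surjection $G_{F^+}\to\Gamma_m$.*

*Proof.* Suppose that we have a surjection onto $\Gamma_m$. The kernel $M$ of $\Gamma_{m+1}\to\Gamma_m$ is a finite $\mathbb F_p$-vector space. The obstruction to lifting is a class $o\in H^2(F^+,M)$. It vanishes at the real places, because involutions lift, and at almost all finite places. By (S1) we may assume that it is locally trivial everywhere.

Let $M^*$ be the Cartier dual. Choose $F_1/F^+$ totally real, cyclic of degree $p$, and linearly disjoint from $F^+(M^*)$. A locally trivial class in $H^1(F_1,M^*)$ is inflated from $\operatorname{Gal}(F_1(M^*)/F_1)$. It is therefore a restriction from $F^+$, and its corestriction is zero. Restriction and corestriction are adjoint under Poitou–Tate duality, so $o$ vanishes over $F_1$.

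Thus a lift exists. By Ikeda's theorem, a finite embedding problem with abelian kernel over a number field has a surjective solution if it has a solution [FJ, §16.4]. Apply this to the quotient of $\Gamma_{m+1}$ by an open normal subgroup that meets $M$ trivially and lies in the Frattini subgroup. ∎

Apply the lemma with $m=m_0$. We obtain
$$\mathcal R:G_{F^+}\twoheadrightarrow\Gamma_{m_0}\to\mathcal G_n(A/\varpi^{m_0}I).$$
Each place above $v\in S$ inherits a family, by restricting $\mathcal R_v$ and conjugating by an element of $\Gamma$. We keep the notation $S$ and $\mathcal R_v$.

Both $\mathcal R$ and $\mathcal R_v$ have finite image modulo $\varpi^{m_0}$. Outside $S$, inertia has finite image under $\mathcal R$, and is trivial almost everywhere. So after one more soluble extension we have the following:

- $\mathcal R$ is unramified outside $S$;
- for $v\in S$, the family $\mathcal R_v$ is defined on $G_{F_v}$ and agrees with $\mathcal R$ modulo $\varpi^{m_0}I$.

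For the second point, note that they agree modulo $I$, and we can make both trivial modulo $\varpi^{m_0}$. The field $F$ is now fixed.

### 3.2. Improving the approximation

**Proposition 3.2.1.** *There is an integer $\nu$ such that for every $k\ge m_0$ we can find:*

1. *a set $Q_k$ of $\nu$ split places outside $S$ such that, for $w\in Q_k$, we have $q_w\equiv1\pmod{p^{3k}}$ and $\mathcal R(\operatorname{Frob}_w)$ is congruent to some $g_i$ modulo $\varpi^{m_0}$;*
2. *a homomorphism $\mathcal R_k:G_{F^+,S\cup Q_k}\to\mathcal G_n(A/\varpi^kI)$, congruent to $\mathcal R$ modulo $\varpi^{m_0-e}I$ and conjugate to $\mathcal R_v$ at each $v\in S$.*

*Proof.* Let $M=M_n(I/\varpi^{e+1}I)$, with the adjoint action through $\mathcal R$. Let $M^*$ be its Pontryagin dual twisted by $\epsilon$. Using the trace, we regard the elements of $M^*$ as matrices.

*Step 1: choice of places.* All cocycles $G_{F,S}\to M^*$ factor through one finite Galois extension $L_1/F$, because the action has finite image and $M^*$ has finite exponent. Let $L_\infty$ be the field cut out by $G_F\to\Gamma_{m_0}$. Let $\Sigma$ be the finite set of elements of $\operatorname{Gal}(L_1L_\infty/F)$ lifting one of the $g_i$, and put $\nu=|\Sigma|$. By Chebotarev, for each $\gamma\in\Sigma$ there is a place as in (1) whose Frobenius agrees with $\gamma$ on $L_1$. These places form $Q_k$.

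Let $\psi$ be a cocycle of $G_{F,S}$ with values in $M^*$ that is locally trivial at $Q_k$. For $\gamma\in\Sigma$ above $g_i$ we have $\psi(\gamma)\in(\gamma-1)M^*$. Since $\epsilon(\gamma)=1$, this gives $\operatorname{tr}(g_i\psi(\gamma))=0$.

Apply this to $\gamma$ and $\kappa\gamma$, with $\kappa\in\operatorname{Gal}(L_1L_\infty/L_\infty)$. We get $\operatorname{tr}(g_i\psi(\kappa))=0$ for all $i$, so $\varpi^{e_0}\psi(\kappa)=0$. Thus $\varpi^{e_0}\psi$ comes from $\operatorname{Gal}(L_\infty/F)$. In that group $z$ is central and acts on $M^*$ by $\epsilon(z)$, so $\epsilon(z)-1$ kills the cohomology.

Restriction from $F^+$ to $F$ has kernel killed by $2$. Hence $\varpi^{e-e_0}$ kills every class in $H^1(G_{F^+,S\cup Q_k},M^*)$ that is locally trivial at $Q_k$.

Let $H^2_S$ be the second cohomology of $G_{F^+,S\cup Q_k}$ with coefficients in $M$, relative to the decomposition groups at $S$. By Poitou–Tate duality, $\varpi^{e-e_0}$ kills the kernel of
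$$H^2_S\to\bigoplus_{w\in Q_k\text{ or }w\mid\infty}H^2(F_w^+,M).\tag{3.1}$$

*Step 2: local obstructions.* Suppose that we have a homomorphism as in (2) modulo $\varpi^mI$, with $m_0\le m<k$, together with its conjugating matrices at $S$. The obstruction to lifting these data modulo $\varpi^{m+e+1}I$ is a class $o\in H^2_S$. It vanishes at the real places. We show that $\varpi^{e_0}o$ vanishes at each $w\in Q_k$.

Lift the images of Frobenius and of a generator of tame inertia to matrices $\phi,\tau$ over $A$. Then $\operatorname{disc}\phi$ divides $\varpi^{e_0}$. Since $\tau\equiv1\pmod{\varpi I}$, we have $\tau^{q_w-1}\equiv1\pmod{\varpi^{3k}I}$. So the tame relation gives $[\phi,\tau]\equiv0\pmod{\varpi^mI}$.

Write the characteristic polynomial of $\operatorname{ad}\phi$ as $X^nP(X)$. Then $P(0)=\pm\operatorname{disc}\phi$ and $\operatorname{ad}\phi\circ P(\operatorname{ad}\phi)=0$. Hence
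$$\tau'=P(0)^{-1}P(\operatorname{ad}\phi)(\tau)$$
commutes with $\phi$ and is congruent to $\tau$ modulo $\varpi^{m-e_0}I$. The pair $(\phi,\tau')$ defines a local representation modulo $\varpi^{3k}I$. This proves that $\varpi^{e_0}o$ vanishes at $w$.

*Step 3: iteration.* By (3.1) we have $\varpi^eo=0$. But $\varpi^eo$ is the obstruction to lifting our data from $A/\varpi^{m-e}I$ to $A/\varpi^{m+1}I$. The kernel of this surjection has square zero because $m\ge2e+1$. So we obtain a solution modulo $\varpi^{m+1}I$ that is unchanged modulo $\varpi^{m-e}I$. Start from $\mathcal R$ and continue until $m=k$. ∎

### 3.3. Patching

For a finite set $Q$ of split places, let $R_Q$ be the ring classifying conjugate self-dual pseudodeformations of $\bar r_1$ on $G_{F,S\cup Q}$ that are semistable with weights in a fixed large interval. Let $\mathfrak q_Q$ be the kernel of the point $r_1$. We use three results of Newton–Thorne [NT, §2 and Theorem A].

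- The number of generators of $R_Q$ is bounded in terms of $|Q|$.
- Consider the classes in $H^1(G_{F^+,S\cup Q},\operatorname{ad}r_1/\varpi^k)$ that are torsion semistable above $p$. Their natural map to $\operatorname{Hom}(\mathfrak q_Q/\mathfrak q_Q^2,\mathcal O/\varpi^k)$ has kernel and cokernel killed by a power of $p$ depending only on the image of $r_1$.
- The module $\mathfrak q_\emptyset/\mathfrak q_\emptyset^2$ is finite, since the adjoint Bloch–Kato Selmer group of $r_1$ vanishes. This requires $r_1$ to be automorphic with enormous image, which follows from hypotheses (3) and (4).

We index each $Q_k$ by $w\in\{1,\dots,\nu\}$. Choose Frobenius lifts $\phi_w$ and generators $\tau_w$ of tame inertia. In $R_{Q_k}$ put
$$d_w=\operatorname{disc}(\phi_w),\qquad y_{w,j}=\operatorname{tr}\big(\phi_w^j(\tau_w-1)\big)\quad(0\le j<n).$$
Write $(y)$ for the ideal generated by the $y_{w,j}$.

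**Lemma 3.3.1.** *For large $k$, the module $\mathfrak q_{Q_k}/(\mathfrak q_{Q_k}^2+(y))$ is killed by a power of $p$ independent of $k$.*

*Proof.* Up to a bounded power of $p$, a homomorphism from this module to $\mathcal O/\varpi^k$ comes from a cocycle $\kappa$ with $\operatorname{tr}(r_1(\phi_w)^j\kappa(\tau_w))=0$ for all $w,j$. The matrix $\kappa(\tau_w)$ also commutes with $r_1(\phi_w)$. These two conditions imply that it is killed by a fixed power of $\operatorname{disc}r_1(\phi_w)$, and this discriminant divides $\varpi^{e_0}$.

So a bounded multiple of $\kappa$ is unramified at $Q_k$, and the case $Q=\emptyset$ bounds its order. This proves the assertion modulo $\varpi^k$. Nakayama's lemma gives the rest. ∎

Let $U$ be a level for $\mathbf G$ that is Iwahori above $p$ and hyperspecial outside $S$. Take it so small at the other places of $S$ that $r_1$ contributes and all arithmetic stabilizers are trivial. Let $M_\emptyset$ be the $\mathcal O$-module of forms of level $U$ and of the weight of $r_1$, localized at $\bar r_1$.

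For $w\in Q_k$, let $\Delta_w$ be the quotient of $k(w)^\times$ of order $p^{2k}$. Replace $U_w$ by the kernel of the map from the Iwahori subgroup to $\Delta_w^n$. Let $M_k$ be the localized module of forms of this level, *reduced modulo $\varpi^k$*. By (S3) it is an $R_{Q_k}$-module.

**Lemma 3.3.2.** *The group $\prod_w(\mathbb Z\times\Delta_w)^n\rtimes S_n$ acts $R_{Q_k}$-linearly on $M_k$. Let $x_{w,i}$ and $1+T_{w,i}$ be the elements corresponding to $\phi_w$ and $\tau_w$ in the $i$-th factor. Put $\mathfrak a=(T_{w,i})$ and $\mathcal W=S_n^\nu$.*

1. *On $M_k$ we have $y_{w,j}=\sum_ix_{w,i}^jT_{w,i}$ and $d_w=\prod_{i<i'}(x_{w,i}-x_{w,i'})^2$.*
2. *For fixed $j$ and large $k$, the module $M_k/\mathfrak a^j$ is free over $\mathcal O[T]/(\varpi^k,\mathfrak a^j)$.*
3. *The trace map $(M_k/\mathfrak a)_{\mathcal W}\to M_\emptyset/\varpi^k$ is surjective, and its kernel is killed by $n!$.*

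*Proof.* The Hecke algebra of the pro-unipotent radical of the Iwahori subgroup has a basis $[g]$ indexed by the torus normalizer modulo its pro-unipotent part. Its relations are the braid relations and
$$[s]^2=q_w[s^2]+\sum_{a\in k(w)^\times}[\alpha_s^\vee(a)][s]$$
for the standard lifts $s$ of simple reflections [Vi]. On $M_k$ we have $q_w=1$. The sum vanishes, since it is divisible by $(q_w-1)/p^{2k}$. Also $-1$ is trivial in $\Delta_w$. So $g\mapsto[g]$ gives the stated group action.

The Bernstein elements reduce to the elements of $(\mathbb Z\times\Delta_w)^n$. Their symmetric functions give the characteristic polynomials of elements of the Weil group [ACC+, §2.2]. This proves (1).

Before reduction, the module of forms is free over $\mathcal O[\prod\Delta_w^n]$. This proves (2). It also identifies $M_k/\mathfrak a$ with the forms of Iwahori level at $Q_k$, modulo $\varpi^k$.

We may prove (3) before localizing. As a $\mathcal W$-module, the space of Iwahori level is then the space of level $U$ tensored with $\bigotimes_wC_w$. Here $C_w$ is the module of functions on the flag variety over $k(w)$.

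The sum of all elements of $S_n$ acts on $C_w$ by summing over all flags. So $(C_w)_{S_n}$ is the direct sum of $\mathcal O/\varpi^k$ and a module killed by $n!$. The same then holds for the tensor product over $w$. ∎

It is essential that the bound in (3) does not depend on $\nu$.

For $v\mid p$, every Artinian quotient of $\mathcal R_v$ is torsion semistable. Indeed, $A$ embeds in the product of its specializations at classical points of $Y$. By Chevalley's lemma, each Artinian quotient factors through its image in a finite subproduct. Hence $\mathcal R_k$ defines a map $R_{Q_k}\to A/\varpi^k$.

Put $\mathbf O=\prod_k\mathcal O$, $\mathbf R=\prod_kR_{Q_k}$ and $\mathbf M=\prod_kM_k$, with $k$ running over large integers. Since $A$ is compact, limits along a fixed non-principal ultrafilter give a homomorphism $\mathbf R\to A$ extending $\mathbf O\to\mathcal O$. By Proposition 3.2.1, the images of $d_w$ and $y_{w,j}$ satisfy
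$$d_w\mid\varpi^{e_0},\qquad y_{w,j}\in\varpi^{m_0-e}I.\tag{3.2}$$
Define
$$\mathbf H=\mathbf M_{\mathcal W}\otimes_{\mathbf R}A,\qquad\mathbf H'=\varpi^{e_0}n!\,\mathbf H.$$

**Proposition 3.3.3.** *The module $\mathbf H'/\bigcap_j\varpi^j\mathbf H'$ is finitely generated over $A$. For $i=0,1$, there is a surjection $\mathbf H/\mathfrak p_i\to M_\emptyset\otimes_{R_\emptyset,r_i}\mathcal O$ whose kernel is killed by $\varpi^{e_0}n!$.*

*Proof.* Let $\mathbf N$ be the kernel of $\mathbf M_{\mathcal W}\to\prod_kM_\emptyset/\varpi^k$. By Lemma 3.3.2 (3), $n!\mathbf N$ lies in the image of $\sum T_{w,i}\mathbf M$. Inverting the Vandermonde matrix in Lemma 3.3.2 (1) gives
$$d_wT_{w,i}\mathbf M\subset\sum_jy_{w,j}\mathbf M.$$
Apply (3.2) to each term separately. We find that the image of $\varpi^{e_0}n!\,\mathbf N$ in $\mathbf H$ lies in $\varpi^{m_0-e}I\mathbf H$.

Since $I\subset\mathfrak p_i$, this gives the second assertion. We also have $\varpi^{m_0-e}\mathbf H\subset\varpi\mathbf H'$, and $\mathbf M_{\mathcal W}/\mathbf N$ is finitely generated over $\mathbf O$. So $\mathbf H'/\varpi$ is finitely generated over $A$. The first assertion follows because $A$ is $\varpi$-adically complete. ∎

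**Proposition 3.3.4.** *For every $j$ there is an $A$-linear surjection $\mathbf H[1/p]\to A[1/p]/\mathfrak p_1^j$.*

*Proof.* Put $\mathbf R_E=\mathbf R\otimes_{\mathbf O}E$ and $V=\mathbf M\otimes_{\mathbf O}E$. Let $\mathfrak q$ be the maximal ideal of $\mathbf R_E$ given by $r_1$. It is finitely generated, and $\mathfrak q=\mathfrak q^2+(y)$ by Lemma 3.3.1. So $(y)$ generates $\mathfrak q$ after localization, and $E[y]/(y)^j\to\mathbf R_E/\mathfrak q^j$ is surjective.

The $d_w$ are invertible on $V_{\mathfrak q}$. There, the $y$ and the $T$ are related by an invertible linear substitution with coefficients in the commuting operators $x_{w,i}$. Therefore
$$V/\mathfrak q^j=(V/\mathfrak a^j)_{\mathfrak q}.$$
By Lemma 3.3.2 (2), this module is free over $E[T]/\mathfrak a^j$. Making the substitution in its associated graded module shows that it is free over $E[y]/(y)^j$.

Its $\mathcal W$-coinvariants form a direct summand, so they are also free. They are nonzero, since they surject onto $M_\emptyset\otimes_{R_\emptyset,r_1}E$. It follows that $E[y]/(y)^j\cong\mathbf R_E/\mathfrak q^j$, and that $V_{\mathcal W}$ surjects onto this ring. Tensor with $A[1/p]/\mathfrak p_1^j$. ∎

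*Proof of Theorem 3.1.1.* Suppose that $M_\emptyset\otimes_{R_\emptyset,r_0}E=0$. By Proposition 3.3.3, the finitely generated module $\mathbf H''=\mathbf H'/\bigcap\varpi^j\mathbf H'$ has zero fibre at $\mathfrak p_0$. So it is killed by some $f\in A\setminus\mathfrak p_0$.

By the same proposition, $\mathbf H/\mathfrak p_1$ is finitely generated over $\mathcal O$ up to bounded torsion. Hence so is $\mathbf H/\mathfrak p_1^j$. The image of $\mathbf H'$ in $A[1/p]/\mathfrak p_1^j$ is therefore a lattice, and is a quotient of $\mathbf H''$.

Thus $f\in\mathfrak p_1^jA[1/p]$ for all $j$. Since $A$ is a Noetherian domain, $f=0$, a contradiction. So $r_0$ occurs in $M_\emptyset$. It is irreducible, hence automorphic by (S3). ∎

## 4. The classicality theorem

Let $\rho$ be regular, strongly irreducible and $p$-adically automorphic. In §4.1 we find an automorphic representation linked to $\rho$ away from $p$. In §4.2 we correct its weights and its monodromy at $p$. In §4.3 we apply Sections 2 and 3. The case $n=1$ is class field theory, so let $n\ge2$.

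### 4.1. An automorphic point on the same component

**Lemma 4.1.1.** *Suppose that $\rho$ lies in the Zariski closure of a set $\mathcal C$ of representations of $G_{F,S}$ whose irreducible members are polarized. Then there are an irreducible $\rho'\in\mathcal C$ and a continuous representation of $G_{F,S}$ over a connected normal affinoid which specializes to $\rho$ and $\rho'$.*

*In particular, $\rho$ is polarized, $\bar\rho^{\,ss}\cong\bar\rho'^{\,ss}$, and $\rho\sim\rho'$ at every $v\nmid p$.*

*Proof.* Take an irreducible component of the closure through $\rho$. The irreducible locus is open, so it contains some $\rho'\in\mathcal C$ on this component. Over that locus the pseudorepresentation comes from an Azumaya algebra [Ch, §2].

Normalize the component and take the $PGL_n$-torsor of trivializations of this algebra. Its analytification is connected and normal, so (S4) gives the family. The pairings with multiplier $\epsilon^{1-n}$ form a line bundle, on which transposition acts by a constant sign. That sign is $+1$ at $\rho'$. ∎

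By (S1), we may now assume that (S3) applies and that all places of $S$ are split.

For a sufficiently small level at $p$, the forms of any weight modulo $\varpi^k$ are a sum of copies of the forms of weight zero. So the Zariski closure of the eigenforms of one weight, with fixed tame level and all levels at $p$, does not depend on the weight. We may therefore take $\mathcal C$ to consist of forms of a strictly dominant weight. Fix an automorphic $\rho'$ of such a weight as in Lemma 4.1.1.

### 4.2. Raising the level at $p$

**Notation 4.2.1.** Call an embedding into $\bar{\mathbb Q}_p$ *marked* if it induces one of the chosen places of $F$ above $p$. Let $G'$ be the subgroup of $G_{F(\zeta_{p^\infty})}$ that maps into the identity component of the Zariski closure of the projective image of $\rho$.

Choose a prime $l>n$ and put $d=nl$. Choose a cyclic extension $M_1/F$ of degree $l$ as in (S2), such that $G'$ surjects onto its Galois group. Choose algebraic characters $\chi,\eta$ of $G_{M_1}$ as follows.

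- We have $\chi\chi^c=\epsilon^{n-d}$, and $\chi$ has weight $0$ at the marked embeddings.
- We have $\eta\eta^c=1$ and $\bar\eta=1$. The weights of $\eta$ above each marked embedding of $F$, in cyclic order, form a non-constant arithmetic progression.

Put $\xi_h=\operatorname{Ind}(\chi\eta^h)$. For large $h$, the representation $\rho\otimes\xi_h$ is regular and polarized. Let $\mu_h$ be the corresponding highest weight for the group $\mathbf G$ in $d$ variables.

After a soluble extension, $\rho$, $\rho'$ and all the $\xi_h$ are semistable at every place and unramified outside a finite set $S$ of split places.

**Proposition 4.2.2.** *For all large $h$ there is an automorphic representation $\sigma$ of dimension $d$ such that:*

1. *$\sigma$ has the weights and the semisimplified reduction of $\rho\otimes\xi_h$;*
2. *$\sigma$ has the monodromy type of $\rho\otimes\xi_h$ at each $v\mid p$, and that of $\rho'\otimes\xi_h$ at each $v\nmid p$;*
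3. *the Zariski closure of its image contains $SL_d$.*

We need two lemmas. The first is a form of the description of monodromy by types [Sh].

**Lemma 4.2.3.** *Let $\lambda$ be a partition of $d$, and let $K_v(1)\subset GL_d(\mathcal O_{F_v})$ be the first congruence subgroup. There is a virtual unipotent character $R_\lambda$ of $GL_d(k(v))$, with $R_\lambda(1)>0$, that has the following property. For generic irreducible $\pi_v$, the multiplicity $\langle R_\lambda,\pi_v^{K_v(1)}\rangle$ is $1$ if $\pi_v$ is Iwahori-spherical of monodromy type $\lambda$, and is $0$ otherwise.*

*Proof.* Unipotent characters occur only when $\pi_v$ is Iwahori-spherical. If it is generic of type $\lambda$, it is induced from unramified twists of Steinberg representations. Then $\pi_v^{K_v(1)}$ is induced from the Steinberg representation of the Levi subgroup of type $\lambda$.

Identify unipotent characters with Schur functions in such a way that these induced characters are the complete symmetric functions $h_\lambda$. Let $R_\lambda$ be the dual basis, which consists of the monomial functions $m_\lambda$. The degree of a character is $\prod_{i=1}^d(q_v^i-1)$ times the value of its symmetric function at $(q_v^{-1},q_v^{-2},\dots)$, as one checks on the $h_\lambda$. This value is positive for $m_\lambda$. ∎

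Let $\chi_\mu$ be the character of highest weight $\mu$. If $\gamma$ is a non-central element of $\mathbf G(F^+\otimes\mathbb R)$, then
$$\chi_{\mu_h}(\gamma)=o(\chi_{\mu_h}(1))\qquad(h\to\infty).\tag{4.1}$$
Indeed, work in a factor where $\gamma$ is not central. The Weyl character formula bounds $\chi_{\mu_h}(\gamma)$ by a fixed sum of Weyl dimension products for proper Levi subgroups. The roots outside such a subgroup span the root space, so one of the omitted factors tends to infinity.

The second lemma uses the equidistribution of Hecke eigenvalues, as in [Se].

**Lemma 4.2.4.** *Fix a level $U$ with trivial arithmetic stabilizers, hyperspecial at the inert places. Among the forms of level $U$ and weight $\mu_h$, those whose algebraic monodromy group does not contain $SL_d$ span a space of dimension $o(\chi_{\mu_h}(1))$.*

*Proof.* Fix a split place $w\nmid p$ at which $U$ is hyperspecial. The trace of a spherical Hecke operator at $w$ with unit determinant is a fixed finite linear combination of values $\chi_{\mu_h}(\gamma)$, with $\gamma\in\mathbf G(F^+)$. The only central $\gamma$ that can occur is $1$.

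By (4.1), the Satake parameters $(\alpha_1,\dots,\alpha_d)$ at $w$, taken modulo scalars, become equidistributed for the Plancherel measure. They lie in a fixed compact set, and the limit measure gives mass zero to proper subvarieties. There are three kinds of $r=r(\pi)$ to exclude.

*Reducible representations.* Let $s\subset r$ have dimension $i$, with $0<i<d$. The algebraic character $(\det s)^d(\det r)^{-i}$ has bounded conductor, and for each $h$ there are boundedly many choices for its weights. So it belongs to a list of bounded length. Hence $\prod_{j\in\mathcal I}\alpha_j^d/\prod_j\alpha_j^i$ takes one of boundedly many values, for some set $\mathcal I$ of size $i$. Along a subsequence of any sequence of $h$, the values that occur converge. The limiting hypersurfaces have measure zero.

*Irreducible but not strongly irreducible representations.* By regularity and Clifford theory, $r$ is induced from a proper extension of degree at most $d$, unramified outside a fixed set. There are finitely many such fields. For each, choose $w$ whose Frobenius fixes none of its embeddings. Then $\sum\alpha_j=0$.

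*Other strongly irreducible representations.* The image normalizes one of finitely many conjugacy classes of proper irreducible semisimple subgroups of $SL_d$. These have rank less than $d-1$. So the Satake parameter lies in a fixed proper subvariety. ∎

*Proof of Proposition 4.2.2.* Choose $p^a>d^2$. Choose split places $v_1,v_2\notin S$ with $q_{v_i}\equiv1\pmod{p^a}$ and with very large residue characteristic. Let $U_{v_i}$ be the pro-unipotent radical of the Iwahori subgroup. Each of these two conditions alone makes all arithmetic stabilizers trivial. Put $U_v=K_v(1)$ for $v\in S$, and take $U$ hyperspecial elsewhere.

Let $\mathcal A(\mu)$ be the space of forms of level $U$ and weight $\mu$, localized at the reduction of $\rho\otimes\xi_h$. That reduction does not depend on $h$. The space carries actions of
$$\mathsf G=\prod_{v\in S}GL_d(k(v))=\mathsf G^p\times\mathsf G_p$$
and of the Sylow $p$-subgroups $\Delta_i$ of $(k(v_i)^\times)^d$.

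For each $i$, the lattice of integral forms is projective over $\mathcal O[\mathsf G\times\Delta_i]$. So its character $\Theta_\mu$ vanishes on elements of order divisible by $p$. The pro-$p$ group $U_p$ acts trivially on the semisimplified reduction of the coefficient module. Comparing Brauer characters gives
$$\Theta_\mu(g)=\Theta_0(g)\,\chi_\mu(g_p)\tag{4.2}$$
for $g\in\mathsf G$ of order prime to $p$. Here $g_p$ is lifted to a $p$-adic matrix of the same order.

Let $R=R^p\otimes R_p$ be the product over $v\in S$ of the characters $R_{\lambda_v}$, for the types $\lambda_v$ required in (2).

*Step 1: positivity away from $p$.* Let $\mu'$ be the weight of $\rho'\otimes\xi_{h'}$ for one large $h'$. This representation is automorphic by (S2), and $\mu'$ is strictly dominant. So all forms of weight $\mu'$ are generic. By Lemma 4.2.3, each contributes nonnegatively to $\langle R^p,\mathcal A(\mu')\rangle$, and $\rho'\otimes\xi_{h'}$ contributes positively. Then (4.2) gives $\langle R^p,\mathcal A(0)\rangle>0$.

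*Step 2: the count.* The centre $Z$ of $\mathsf G_p$ acts trivially on $\mathcal A(\mu_h)$. Indeed, for $\pi$ in this space, $\det r(\pi)/\det(\rho\otimes\xi_h)$ has weight zero and trivial reduction. On inertia above $p$ it is given by the tame central character of $\pi$, which must therefore be trivial.

The centre also acts trivially on $R_p$. By (4.1) and (4.2),
$$\lim_{h\to\infty}\frac{\langle R,\mathcal A(\mu_h)\rangle}{\chi_{\mu_h}(1)}=\frac{|Z|\,R_p(1)}{|\mathsf G_p|}\,\langle R^p,\mathcal A(0)\rangle>0.$$
By Lemma 4.2.4, the forms that fail (3) contribute $o(\chi_{\mu_h}(1))$. The others are generic. They contribute nonnegatively, and they contribute positively only if they have the required types at $S$.

*Step 3: the auxiliary places.* By projectivity, all characters of $\Delta_i$ contribute equally to $\langle R,\mathcal A(\mu_h)\rangle$. At most a fraction $\binom d2/p^a<\frac12$ of them have two equal components.

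So for large $h$, some form satisfying (3) has the required types at $S$ and has characters with distinct components at both $v_1$ and $v_2$. Its monodromy operators at these two places vanish. Let $\sigma$ be its Galois representation. ∎

### 4.3. Proof of the main results

**Theorem 4.3.1.** *The representation $\rho$ is automorphic.*

*Proof.* Fix $h$ and $\sigma$ as in Proposition 4.2.2, and put $m=n!$. Let $w$ be the length of an interval containing the weights of $\sigma$. Choose an even integer $H\ge2pw$ that is very large compared with the weights of $\xi_h$.

After a soluble extension, $4H$ divides the ramification index of each $F_v/\mathbb Q_p$. So at each chosen place above $p$ there are signs $s_1,s_2$ as in Theorem 2.4.1. We can arrange that $s_1(\tau)=s_2(\tau)=1$ for some marked $\tau$.

Choose a cyclic extension $M_2/F$ of degree $2m$ as in (S2). We take it split above $p$ and linearly disjoint from the field cut out by $\rho,\sigma,\xi_h,\epsilon$ [BLGGT, §A.2].

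Label the places above each chosen $v\mid p$, in cyclic order, by the pairs $(i,j)$ of Theorem 2.4.1 in order of increasing $i+2j$. Let $\psi$ be a character of $G_{M_2}$ with $\psi\psi^c=\epsilon^{d-2md}$ that has the weights of $\chi_{ij}$ at the place $(i,j)$. Put $\xi=\operatorname{Ind}\psi$ and
$$r_0=\rho\otimes\xi_h\otimes\xi,\qquad r_1=\sigma\otimes\xi.$$
Both are regular and polarized, and they have the same semisimplified reduction. We check the remaining hypotheses of Theorem 3.1.1.

*Linking.* The Jordan blocks of the monodromy of $\rho\otimes\xi_h$ have size at most $n$, so their sizes divide $m$. Theorem 2.4.1 gives $r_0\sim r_1$ at the chosen places above $p$. Duality gives it at the other places above $p$.

At $v\nmid p$ we have $\rho\otimes\xi_h\sim\rho'\otimes\xi_h\sim\sigma$, by Lemma 4.1.1 and Lemma 2.1.2 (3). The middle term is pure. Hence $r_0\sim r_1$ by Lemma 2.1.2 (2a).

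*The elements $g_i$.* Write $r_i=s\otimes\operatorname{Ind}_M^F\theta$, where
$$(s,M,\theta)=(\rho,\ M_1M_2,\ \chi\eta^h\psi)\quad\text{or}\quad(\sigma,\ M_2,\ \psi).$$
Since $l$ is prime to $2m$, the extension $M/F$ is cyclic, and $G'$ surjects onto its Galois group.

The Zariski closure $\mathbf D$ of the projective image of $G'$ under $s$ is connected, semisimple and irreducible. Its weights on $s$ are distinct, because the Sen operator of $s$ has distinct eigenvalues and lies in the Lie algebra of its algebraic monodromy group.

Let $C\subset\operatorname{Gal}(M/F)$ be a subgroup. For a coset $\gamma C$ put $\theta_{\gamma C}=\prod_{g\in\gamma C}\theta^g$. Different cosets give different weights above $\tau$, by the arithmetic progressions we chose and the size of $H$.

The ratio of two of these characters has infinite order and is inverted by $c$. Characters of the cyclotomic extension are fixed by $c$. So the ratio still has infinite order on $G_{M(\zeta_{p^\infty})}$.

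Taking $C=1$, we see that the summands $s\otimes\theta^g$ are irreducible and pairwise non-isomorphic on $G'\cap G_M$. Thus $r_i|_{G'}$ is irreducible.

We claim that the elements with distinct eigenvalues under $r_i$ are dense in $G'$. Let $g\in G'$ generate the subgroup $C$ of $\operatorname{Gal}(M/F)$. The eigenvalues of $(\operatorname{Ind}\theta)(g)$ are the $|C|$-th roots of the numbers $\theta^\gamma(g^{|C|})$, one number for each coset. Multiplying $g$ by $x\in G'\cap G_M$ multiplies these numbers by $\theta_{\gamma C}(x)$. So an arbitrarily small change of $g$ makes them distinct.

Next multiply $g$ by an element of the commutator subgroup of a small open subgroup of $G_M$. This does not change $(\operatorname{Ind}\theta)(g)$, and such elements are Zariski dense in $\mathbf D$. So we can make the eigenvalue ratios of $s(g)$ avoid any given finite set. This proves the claim.

The two dense open subsets of $G'$, for $r_0$ and for $r_1$, have dense intersection. By Burnside's theorem, this intersection contains the required $g_i$.

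*The element $z$.* Consider three homomorphisms on $G_{M_1M_2}$: the projective representation of the pair $(\rho,\sigma)$; the collection of ratios of conjugates of $\chi\eta^h$ and of $\psi$; and $\epsilon$. The first has semisimple Lie algebra. The other two are abelian, and $c$ acts on them by $-1$ and $+1$ respectively.

So the Lie algebra of the joint image is the product of the three. In particular, some $z$ is killed by the first two homomorphisms and has $\epsilon(z)\ne1$. Then $r_0(z)$ and $r_1(z)$ are scalar.

Finally, $r_1$ is automorphic by (S2). Theorem 3.1.1 shows that $r_0$ is automorphic. By (S2) and (S1), so is $\rho$. ∎

**Corollary 4.3.2.** *In the setting of §1.1, if $\rho_x$ is regular and strongly irreducible, then $\tilde H^0(U^p)[x]$ contains a nonzero locally algebraic vector.*

*Proof.* The classical points of tame level $U^p$ are Zariski dense in $\operatorname{Spec}\mathbb T(U^p)$. The reducible locus is closed, so $\rho_x$ is $p$-adically automorphic. By Theorem 4.3.1 and (S3), $\rho_x=r(\pi)$ for an automorphic representation $\pi$ of $\mathbf G$ that is unramified at the inert places. It remains to see that $\pi$ has $U_v$-fixed vectors at each split place $v\nmid p$.

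Lemma 4.1.1 puts $\rho_x$ in a family over a domain with an irreducible $r(\pi')$, where $\pi'$ has tame level $U^p$. Both representations are pure at $v$. Pure specializations of such a family have the same Weil–Deligne representation on inertia, including the monodromy operator [Sa].

The generic representations $\pi_v$ and $\pi'_v$ are therefore induced from the same discrete series up to unramified twists. So they are isomorphic on a maximal compact subgroup containing $U_v$, and $\pi_v^{U_v}\ne0$. Thus $\pi$ gives locally algebraic vectors in $\tilde H^0(U^p)[x]$. ∎
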